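\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}

\title{Finsler metrics having common geodesics with\\ Berwald or Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a Berwald metric, possibly Riemannian. The sum of a parallel Finsler metric and a closed 1-form has the same geodesics as $F$; we call such metrics trivial. Theorem 1 says that in dimension $\ge3$ a nontrivial Finsler metric with these geodesics can exist only if, locally, a nontrivial Riemannian one exists. As an application (Corollary 1) we solve the smooth version of Hilbert's 4th problem for all locally symmetric spaces of nonconstant curvature, including the complex and quaternionic projective spaces and the Cayley plane.

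If $F$ is not Riemannian, more is true. Theorem 2 shows that nontrivial metrics live on cones, and describes the reversible ones by a Crofton formula. Theorem 3 shows that there are none if the manifold is closed, or if $F$ is complete and not flat.
\end{abstract}

\section{Definitions and results}

Let $M$ be a connected manifold of dimension $n\ge2$. By a \emph{Finsler metric} we mean a function on $TM$ which is $C^\infty$ and positive outside the zero section, and is convex and positively homogeneous of degree 1 on each tangent space. Neither strict convexity nor reversibility is required.

A Finsler metric $F$ is \emph{Berwald} if it is invariant under the parallel transport of a torsion-free connection $\nabla$. It is \emph{essentially Berwald} if, in addition, it is not Riemannian. By \cite{Sz} and \cite[Theorem 1]{Ma} (see also \cite{MT}), $\nabla$ is the Levi-Civita connection of a Riemannian metric $g=\la\cdot,\cdot\ra$, which we fix. We call $F$ \emph{complete} or \emph{flat} if $g$ is.

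We say that a Finsler metric $\bar F$ is \emph{geodesically equivalent} to $F$ if all geodesics of $\nabla$ solve the Euler--Lagrange equations of $\bar F$. For strictly convex metrics this means that $F$ and $\bar F$ have the same oriented unparametrized geodesics. A Riemannian metric is \emph{affine equivalent} to $F$ if its Levi-Civita connection is $\nabla$.

\begin{example}[Trivial metrics]
Suppose $\bar F=F_0+\beta$, where $F_0$ is a Finsler metric invariant under the parallel transport of $\nabla$ and $\beta$ is a closed 1-form. Then $\bar F$ is geodesically equivalent to $F$. We call such $\bar F$ \emph{trivial}. Symmetrizing, one sees that a Riemannian metric is trivial exactly when it is affine equivalent to $F$.
\end{example}

\begin{example}[Hilbert's 4th problem]\label{ex:flat}
Let $F$ be a Minkowski metric on $\R^n$. For a smooth positive even function $\Phi$ on $S^{n-1}\times\R$, the metric
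$\bar F(x,v)=\int_{S^{n-1}}|\la\xi,v\ra|\,\Phi(\xi,\la\xi,x\ra)\,d\xi$
is geodesically equivalent to $F$, see \cite{Po}. It is nontrivial if $\Phi$ depends on its second argument.
\end{example}

Riemannian metrics $\bar F$ are well understood. They correspond to solutions of a linear system of finite type \cite{Si2,EM}, and their local normal forms go back to Levi-Civita \cite{LC}. For essentially Berwald $F$, Matveev \cite[Theorem 2]{Ma} reduced this system to
\begin{equation}\label{matv}
a^{ij}_{\ \ ,k}=\lambda^i\delta^j_k+\lambda^j\delta^i_k,\qquad \lambda^i_{\ ,j}=\mu\,\delta^i_j ,
\end{equation}
and concluded that a geodesically equivalent Riemannian metric is affine equivalent to $F$ if $M$ is closed or if both metrics are complete.

For Finsler metrics $\bar F$ the equations \cite{Ra} are not of finite type, as Example \ref{ex:flat} shows; their formal integrability is studied in \cite{MM}. Solutions are known for constant curvature \cite{Po} and for surfaces \cite{ABe}. The closest result to ours that we know is due to \'Alvarez Paiva and Barbosa Gomes \cite{AB}. They show that $\bar F$ is trivial if $g$ is compact and flat, and that $\bar F$ is a symmetric Finsler metric if it is reversible and $g$ is a compact symmetric space of rank $\ge2$. They record the case of rank one, apart from spheres and their quotients, as open; see the discussion of Problem 11 in \cite{Al}.

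We prove the following three theorems.

\begin{Th}\label{t1}
Let $F$ be a Berwald metric, possibly Riemannian, in dimension $n\ge3$. Suppose a Finsler metric $\bar F$ is geodesically equivalent to $F$ and is not trivial on an open set $O$. Then some nonempty open subset of $O$ carries a Riemannian metric which is geodesically equivalent, but not affine equivalent, to $F$.
\end{Th}

Thus, near each point of an open dense set, either $\bar F$ is trivial or $g$ has one of the nontrivial normal forms of Levi-Civita. One may regard this as a projective counterpart of Szab\'o's theorem.

\begin{Th}\label{t2}
Let $F$ be essentially Berwald. Suppose a Finsler metric $\bar F$ is geodesically equivalent to $F$ and is not trivial on an open set $O$. Then $O$ contains a geodesic ball $B$ with a vector field $Z$ such that
\begin{equation}\label{conc}
\nabla_XZ=X\quad\text{for all }X .
\end{equation}
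If $\bar F$ is reversible, then on $B$
\begin{equation}\label{crofton}
\bar F(y,v)=\int_{S_xM}|\la\tau_y\eta,v\ra|\;\Phi\bigl(\eta,\la\tau_y\eta,Z(y)\ra\bigr)\,d\eta .
\end{equation}
Here $x$ is the centre of $B$, $S_xM$ is the unit sphere of $g$, $\tau_y$ is the radial parallel transport from $x$ to $y$, and $\Phi$ is a smooth even function annihilated by the holonomy algebra of $B$, acting on the first argument. Conversely, given \eqref{conc}, every Finsler metric of the form \eqref{crofton} is geodesically equivalent to $F$.
\end{Th}

Equation \eqref{conc} says that $g$ is locally a cone where $Z\neq0$. It gives the solution $a=Z\otimes Z$, $\lambda=Z$, $\mu=1$ of \eqref{matv}. For irreversible $\bar F$, the proof gives a description analogous to \eqref{crofton} of the fibrewise Fourier transform of $\bar F$.

\begin{Th}\label{t3}
Let $F$ be essentially Berwald. Assume that $M$ is closed, or that $F$ is complete and not flat. Then every Finsler metric geodesically equivalent to $F$ is trivial.
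\end{Th}

The metric $\bar F$ is not assumed to be complete here. The closed flat case is the result of \cite{AB} quoted above.

\begin{Cor}[Hilbert's 4th problem for symmetric spaces]\label{c1}
Let $g$ be locally symmetric and not of constant curvature. Then every Finsler metric geodesically equivalent to $g$, even one defined only on an open subset, is trivial. In particular, on $\mathbb{C}P^m$ and $\mathbb{H}P^m$ with $m\ge2$, on the Cayley plane, and on their noncompact duals, the Finsler metrics with the standard geodesics are precisely those of the form $c\sqrt{g(v,v)}+df(v)$.
\end{Cor}

\begin{Cor}\label{c2}
Let $g$ be a real-analytic Riemannian metric on a closed simply connected manifold of dimension $\ge3$. If some open subset carries a nontrivial Finsler metric geodesically equivalent to $g$, then the whole manifold carries a nontrivial Riemannian metric geodesically equivalent to $g$.
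\end{Cor}

\begin{remark}
Example \ref{ex:flat} shows that complete flat metrics must be excluded in Theorem \ref{t3}. In Section \ref{s:sharp} we show that Theorem \ref{t1} fails for $n=2$, that the conclusions of Theorems \ref{t1} and \ref{t2} need not hold near every point of $M$, and that completeness in Theorem \ref{t3} and analyticity in Corollary \ref{c2} are needed. Our method requires $C^\infty$ metrics, whereas \cite{AB} treats $C^2$ metrics.
\end{remark}

\section{Proofs}

\subsection{Fourier transform and admissible functions}

We identify vectors and covectors by $g$. For a function $f(x,\xi)$ on the slit tangent bundle, $\p f$ is its gradient along the fibre and $Df$ is its horizontal gradient. So $D_Xf=\la Df,X\ra$ is the derivative in the direction $X$ with $\xi$ kept parallel. The operators $D$ and $\p$ commute.

For a vector-valued function $Y$ we put $(D\wedge Y)(X,X')=\la D_XY,X'\ra-\la D_{X'}Y,X\ra$, and define $\p\wedge Y$ likewise. Let $\cR$ be the curvature operator of $g$. It is a symmetric operator on bivectors, equal to the identity for the unit sphere. We have
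\begin{equation}\label{ricci}
D\wedge Df=\cR(\xi\wedge\p f),\qquad D\wedge\p f=-\p\wedge Df ,
\end{equation}
the first formula being the Ricci identity.

Let $L(x,v)$ be smooth for $v\ne0$ and positively homogeneous of degree 1. Along the geodesics of $\nabla$ its Euler--Lagrange equations read $D_v\p L=DL$. Differentiating in $v$ and taking the skew part, we get the Hamel--Rapcs\'ak equation
\begin{equation}\label{hamel}
\p\wedge DL=0 .
\end{equation}
Conversely, contracting \eqref{hamel} with $v$ gives back $D_v\p L=DL$.

Call a smooth function $\rho(x,\xi)$, positively homogeneous of degree 0, \emph{admissible} if
\begin{equation}\label{adm}
D\rho=q\,\xi
\end{equation}
for some function $q$. In other words, $\rho$ does not change when $\xi$ is transported parallelly along a curve orthogonal to $\xi$. Throughout we write $w=\p\rho$; note that $w\perp\xi$. From \eqref{ricci} and \eqref{adm},
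\begin{equation}\label{first}
\cR(\xi\wedge w)=-\xi\wedge Dq,\qquad\qquad D_Xw=qX\quad\text{for }X\perp\xi .
\end{equation}

The next lemma carries over to a curved connection the passage from a metric to its Crofton density, which is classical in the flat case \cite{Po,GS}.

\begin{Lemma}\label{l:four}
To every Finsler metric $\bar F$ geodesically equivalent to $F$ one can assign an admissible function $\rho$ such that $\bar F$ is trivial on an open set $O$ if and only if $q\equiv0$ over $O$.
\end{Lemma}

\begin{proof}
Let $\hat F(x,\cdot)$ be the Fourier transform of the tempered distribution $\bar F(x,\cdot)$ on the Euclidean space $T_xM$. Outside the origin it is smooth and homogeneous of degree $-n-1$, see \cite[Theorems 7.1.16, 7.1.18]{Ho}. It depends smoothly on $x$, because the transform is a continuous linear map between the spaces of smooth homogeneous functions. It commutes with $D$, because parallel transport is a linear isometry.

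The components of $D\bar F$ are Lipschitz on each fibre, so \eqref{hamel} holds in the sense of distributions. Its transform is $\xi\wedge D\hat F=0$. Hence
\[
\rho=|\xi|^{n+1}(\operatorname{Re}\hat F+\operatorname{Im}\hat F)
\]
is admissible. Since $\operatorname{Re}\hat F$ is even and $\operatorname{Im}\hat F$ is odd, $q$ vanishes over $x$ if and only if each $D_X\hat F(x,\cdot)$ is supported at the origin. This means that each $D_X\bar F(x,\cdot)$ is a polynomial, hence linear.

If $\bar F$ is trivial, all $D_X\bar F$ are linear. Conversely, assume that they are linear. Let $\beta_x$ be the mean of $\p\bar F(x,u)$ over $u\in S_xM$. This averaging commutes with $D$ and reproduces linear functions, so $F_0=\bar F-\beta$ satisfies $DF_0=0$. By convexity $\la\p\bar F(x,u),v\ra\le\bar F(x,v)$, and the inequality is strict for $u$ near $-v/|v|$. So $F_0$ is positive, and is a Finsler metric. Finally, \eqref{hamel} holds for $\beta=\bar F-F_0$, which means $d\beta=0$.
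\end{proof}

\begin{remark}\label{r:cos}
For reversible $\bar F$, the Fourier inversion formula says that, up to a nonzero constant factor, $\bar F$ equals
\[
L(x,v)=\int_{S_xM}|\la\xi,v\ra|\,\rho(x,\xi)\,d\xi ,
\]
see \cite[Chapter 3]{Ko}. Conversely, let $\rho$ be any even admissible function. Then $D_X\p_{X'}L=\int\operatorname{sgn}\la\xi,v\ra\,\la\xi,X\ra\la\xi,X'\ra\,q\,d\xi$ is symmetric in $X,X'$, so $L$ satisfies \eqref{hamel}. If $\rho>0$, then $L$ is a strictly convex Finsler metric, and it is nontrivial if $q\not\equiv0$.
\end{remark}

We recall the Riemannian theory \cite{Si2,EM}. For a field $a$ of symmetric operators and a vector field $\lambda$, \emph{Sinjukov's equation} is
\begin{equation}\label{sin}
D\la a\xi,\xi\ra=2\la\lambda,\xi\ra\,\xi .
\end{equation}
The Riemannian metrics geodesically equivalent to $g$ are exactly the metrics $(\det a)^{-1}\la a^{-1}\cdot,\cdot\ra$ with $a$ a positive definite solution. Such a metric is affine equivalent to $g$ if and only if $\lambda\equiv0$. Adding a large multiple of the identity makes any solution positive definite on a given compact set. So for Theorem \ref{t1} it suffices to find a solution of \eqref{sin} with $\lambda\not\equiv0$ on an open subset of $O$.

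\subsection{An algebraic lemma}

The first equation of \eqref{first} says that $\cR(\xi\wedge w)$ is divisible by $\xi$. The following lemma analyses this condition, using only the symmetry of $\cR$.

\begin{Lemma}\label{l:alg}
Let $V$ be a Euclidean space of dimension $n\ge3$. Let $\cL\subset\bigwedge^2V\times\bigwedge^2V$ be a linear subspace such that $\la P,Q'\ra=\la Q,P'\ra$ for all $(P,Q),(P',Q')\in\cL$. For $\xi\ne0$ put
\[
N_\xi=\{(w,u)\in\xi^\perp\times\xi^\perp\mid(\xi\wedge w,\xi\wedge u)\in\cL\}.
\]
Suppose that $N_\xi$ contains a pair with $w\neq0$ for all $\xi$ in a nonempty open set. Then this is so for all $\xi$ in an open dense cone $\Omega\subset V$, for which one of the following holds.
\begin{enumerate}
\item[\rm(a)] There is a constant $K$ such that $u=Kw$ whenever $\xi\in\Omega$ and $(w,u)\in N_\xi$.
\item[\rm(b)] There is a symmetric or skew-symmetric operator $a$, not a multiple of the identity, such that $w\in\operatorname{span}(\xi,a\xi)$ whenever $\xi\in\Omega$ and $(w,u)\in N_\xi$.
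\end{enumerate}
If the pairs in the hypothesis can be chosen with $u=0$, then {\rm(a)} holds with $K=0$.
\end{Lemma}

\begin{proof}
By a \emph{section} we mean a pair of homogeneous polynomial maps $w(\xi),u(\xi)$ of the same degree with values in $N_\xi$. The space $N_\xi$ is defined by linear equations whose coefficients are linear forms in $\xi$. By Cramer's rule, finitely many sections span $N_\xi$ for all $\xi$ outside the zero set of a nonzero homogeneous polynomial. By hypothesis there is a section $(w_0,u_0)$ with $w_0\not\equiv0$. Let $\Omega$ be the complement of that zero set and of $\{w_0=0\}$.

We work in the bigraded ring $\mathcal A=\R[\xi,\eta]/(\xi_1\eta_1+\dots+\xi_n\eta_n)$. It is a unique factorization domain by Nagata's criterion: $\xi_1$ is prime because $n\ge3$, and $\mathcal A[\xi_1^{-1}]$ is a localized polynomial ring. Its units are the nonzero constants, and divisors of nonzero bihomogeneous elements are bihomogeneous. Let $*$ be the involution exchanging $\xi$ and $\eta$.

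To a section we attach the elements $W=\la w(\xi),\eta\ra$ and $U=\la u(\xi),\eta\ra$ of $\mathcal A$. They determine the section, since $w,u\perp\xi$. The assumption on $\cL$ gives
\[
\la\xi\wedge w(\xi),\eta\wedge u_0(\eta)\ra=\la\xi\wedge u(\xi),\eta\wedge w_0(\eta)\ra .
\]
Modulo $\la\xi,\eta\ra$ this reads $WU_0^*=UW_0^*$. Put $f=U_0/W_0$. Taking $(w,u)=(w_0,u_0)$ we get $f^*=f$. Therefore $U=fW$ for every section.

Write $f=C/A$ in lowest terms. Then $A$ divides every $W$. In particular $A$ is bihomogeneous, of degree at most 1 in $\eta$. Since $f^*=f$, we have $A^*=\pm A$. So $A$ has bidegree $(0,0)$ or $(1,1)$.

In the first case $f$ is a constant $K$, because $U_0$ and $W_0$ have the same bidegree. This is (a). In the second case $A=\la a\xi,\eta\ra$, where $a$ is not a multiple of the identity and can be chosen symmetric or skew-symmetric. Every $W$ equals $c(\xi)A$ for a polynomial $c$, so $w(\xi)-c(\xi)a\xi\in\R\xi$. This is (b).

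For the last claim, apply the first paragraph to $\cL\cap(\bigwedge^2V\times0)$. It shows that we may take $u_0=0$, and then $f=0$.
\end{proof}

Call a smooth function $\rho$ on $V\setminus0$, homogeneous of degree 0, \emph{of quadratic type} if
\begin{equation}\label{quad}
\p\rho\wedge\xi\wedge a\xi\equiv0
\end{equation}
for some symmetric operator $a$ that is not a multiple of the identity. Constants are of quadratic type.

\begin{Lemma}\label{l:alg2}
Let $\cL$ be as in Lemma \ref{l:alg}, and let $\rho$ not be of quadratic type. If for each $\xi$ there is $u$ with $(\p\rho(\xi),u)\in N_\xi$, then alternative {\rm(a)} holds.
\end{Lemma}

\begin{proof}
Lemma \ref{l:alg} applies, since $\rho$ is not constant. In case (b), identity \eqref{quad} holds by continuity, so $a$ must be skew-symmetric. Then $\p\rho$ is proportional to $a\xi$ wherever $a\xi\neq0$. Hence $\rho$ is constant on every 2-plane on which the form $\la a\cdot,\cdot\ra$ vanishes and the operator $a$ does not vanish.

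Given $\xi,\xi'$ with $\la a\xi,\xi'\ra\ne0$, choose $\eta\neq0$ orthogonal to $a\xi$ and $a\xi'$. The planes spanned by $\xi,\eta$ and by $\xi',\eta$ are of this kind, so $\rho(\xi)=\rho(\eta)=\rho(\xi')$. Such pairs $\xi,\xi'$ are dense. Thus $\rho$ is constant, a contradiction.
\end{proof}

\subsection{Admissible functions of quadratic type}

The computation in this section is related to the comparison of light cones with projective structures in \cite{MS}.

\begin{Lemma}\label{l:quad}
Let $n\ge3$, and let $\rho$ be admissible on an open set $O\neq\varnothing$. Suppose that for every $x\in O$ the function $\rho(x,\cdot)$ is of quadratic type and $q(x,\cdot)\not\equiv0$. Then \eqref{sin} has a solution with $\lambda\not\equiv0$ on an open subset of $O$.
\end{Lemma}

\begin{proof}
The trace-free symmetric operators satisfying \eqref{quad} at $x$ form the kernel of the nonnegative quadratic form $a\mapsto\int_{S_xM}|w\wedge\xi\wedge a\xi|^2d\xi$, which depends smoothly on $x$. Pass to the open set where this kernel has minimal dimension. After shrinking it, we get a smooth field $a\neq0$ of trace-free symmetric operators satisfying \eqref{quad}.

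By \eqref{first}, $w$ cannot vanish on an open set on which $q\ne0$. So there is a point $(x_0,\xi_0)$ of the unit sphere bundle at which $q$, $w$ and $\xi\wedge a\xi$ are all nonzero. We work near this point. The functions $\rho$ and $\la a\xi,\xi\ra$ have nonzero proportional gradients along the unit spheres. Hence $\la a\xi,\xi\ra=t(x,\rho)$ for a smooth function $t(x,c)$ with $\p t/\p c\ne0$.

Choose $c_1\ne c_2$ close to $\rho(x_0,\xi_0)$ such that $t_i=t(x,c_i)$ is not an eigenvalue of $a(x)$ for $x$ near $x_0$. Put
\[
Q_i=\frac{\la a\xi,\xi\ra-t_i|\xi|^2}{t_2-t_1},\qquad i=1,2 .
\]
These are nondegenerate indefinite quadratic forms, and $Q_1-Q_2=|\xi|^2$. In particular $DQ_1=DQ_2$.

Locally the hypersurface $\{Q_i=0\}$ coincides with $\{\rho=c_i\}$. So \eqref{adm} gives $\xi\wedge DQ_i=0$ on an open piece of the cone $\{Q_i=0\}\subset T_xM$. As $n\ge3$, the form $Q_i$ is irreducible, and this piece is Zariski dense in the cone. Therefore $\xi\wedge DQ_i=Q_i\,\omega_i(\xi)$, where the bivector $\omega_i(\xi)$ is linear in $\xi$. Multiplying by $\xi$ gives $\xi\wedge\omega_i(\xi)=0$. By exactness of the Koszul complex, $\omega_i(\xi)=\xi\wedge\theta_i$ for a vector $\theta_i\in T_xM$. Thus
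\[
Q_1\,\xi\wedge\theta_1=\xi\wedge DQ_1=\xi\wedge DQ_2=Q_2\,\xi\wedge\theta_2 .
\]
On the cone $\{Q_2=0\}$ we have $Q_1=|\xi|^2$, so $\xi\wedge\theta_1=0$ there. The cone is not contained in a line, whence $\theta_1=0$.

We obtain $\xi\wedge DQ_1=0$, that is, $DQ_1=2\la\lambda,\xi\ra\xi$ for some $\lambda$. So $Q_1$ solves \eqref{sin}. Along $\{\rho=c_1\}$ the differentials of $\rho$ and $Q_1$ are nonzero and proportional, and $D\rho\ne0$. Hence $\lambda\not\equiv0$.
\end{proof}

\subsection{Admissible functions not of quadratic type}

For $K\in\R$ we say that \emph{property $(P_K)$} holds at $x$ if, for all $\xi$ in a dense subset of $T_xM$ and all $y\in T_xM$,
\[
(\cR-K)(\xi\wedge y)\in\xi\wedge T_xM\quad\Longrightarrow\quad(\cR-K)(\xi\wedge y)=0 .
\]
By continuity, if the left-hand condition holds for all $\xi\ne0$ with $y=y(\xi)$ continuous, then so does the right-hand one. Alternative (a) of Lemma \ref{l:alg} for the graph of $\cR$ implies $(P_K)$.

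\begin{Lemma}\label{l:const}
Let $n\ge3$, and let $\rho$ be admissible on a connected open set $O$. Suppose that $\rho(x,\cdot)$ is not of quadratic type for any $x\in O$. Then $(P_K)$ holds on $O$ with a constant $K$.
\end{Lemma}

\begin{proof}
By \eqref{first} and Lemma \ref{l:alg2}, applied to the graph of $\cR$, property $(P_{K(x)})$ holds at each $x$ for some $K(x)$, and
\begin{equation}\label{null}
(\cR-K)(\xi\wedge w)=0 .
\end{equation}
Pairing \eqref{null} with $\xi\wedge w$ and integrating over $S_xM$ shows that $K$ is smooth. Let $k$ be its gradient. We must show that $k=0$.

By \eqref{first} and \eqref{null}, $Dq=-Kw+r\xi$ for a smooth function $r$. Apply $D\wedge$ to this equation and use $D\wedge w=\xi\wedge\p q$. We get
\[
(\cR-K)(\xi\wedge\p q)=-(k\wedge w+\xi\wedge m),\qquad m=2K\p q+Dr .
\]
Fix $x$. The image of the symmetric operator $\cR-K$ is orthogonal to its kernel. So by \eqref{null}, for all $\xi,\eta\ne0$,
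\begin{equation}\label{orth}
\la k\wedge w(\xi)+\xi\wedge m(\xi),\ \eta\wedge w(\eta)\ra=0 .
\end{equation}

Let $\iota$ be the contraction with $k$, so that $\iota(\xi\wedge w)=\la k,\xi\ra w-\la k,w\ra\xi$ and $\la k\wedge Y,P\ra=\la Y,\iota P\ra$. Let $u(\xi)$ be the component of $\la k,w\ra k-\la k,\xi\ra m$ orthogonal to $\xi$. Then
\[
k\wedge\iota(\xi\wedge w)=\la k,\xi\ra(k\wedge w+\xi\wedge m)+\xi\wedge u .
\]
Let $\cL$ be the span of all pairs $(\xi\wedge w(\xi),\xi\wedge u(\xi))$. By \eqref{orth} and bilinearity,
\begin{equation}\label{iso}
\la Q,P'\ra=\la\iota P,\iota P'\ra\qquad\text{for all }(P,Q),(P',Q')\in\cL .
\end{equation}
The right-hand side is symmetric in $P,P'$. So Lemma \ref{l:alg2} applies to $\cL$ and gives alternative (a), with some constant $\kappa$.

Take a unit vector $\xi\in\Omega$ and a pair $(w',u')\in N_\xi$ with $|w'|=1$. Since $u'=\kappa w'$, formula \eqref{iso} gives
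\[
\kappa=\la k,\xi\ra^2+\la k,w'\ra^2\le|k|^2 .
\]
Letting $\xi$ tend to the direction of $k$, we see that $\kappa=|k|^2$. Hence $k\in\operatorname{span}(\xi,w')$ for all such $\xi,w'$. In particular $w\wedge\xi\wedge k\equiv0$. If $k\neq0$, then \eqref{quad} holds with $a\xi=\la k,\xi\ra k$, contrary to the assumption.
\end{proof}

\subsection{Holonomy and proof of Theorem \ref{t1}}

For a constant $K$, consider the bundle $E=TM\oplus\R$ with the connection
\begin{equation}\label{conn}
\hat\nabla_X(\xi,p)=\bigl(\nabla_X\xi-KpX,\ X(p)+\la\xi,X\ra\bigr).
\end{equation}
It preserves the form $|\xi|^2+Kp^2$, and its curvature takes values in the subbundle $\{p=0\}$. For $K\ne0$ it is the Levi-Civita connection of the cone metric $K^{-1}dr^2+r^2g$ along $r=1$, under the identification $(\xi,p)\mapsto\xi-Kp\,\p_r$. The connection and the cone have the same holonomy group. Cones are a standard tool for geodesically equivalent Riemannian metrics, see \cite{KM,FM}.

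For $K=0$ the holonomy group consists of maps $(\xi,p)\mapsto(A\xi,p+\la b,\xi\ra)$, with $A$ in the holonomy group of $g$. We call those with $A=\mathrm{id}$ \emph{translations}. The function $p+\la Z,\xi\ra$ on $E$ is parallel if and only if $Z$ satisfies \eqref{conc}. The following fact is essentially contained in \cite[Chapter IV, \S7]{KN}.

\begin{Lemma}\label{l:aff}
Let $K=0$ and let the Riemannian manifold be simply connected. Then either the holonomy group of \eqref{conn} contains a nontrivial one-parameter group of translations, or \eqref{conc} has a solution.
\end{Lemma}

\begin{proof}
Otherwise the translations form a discrete normal subgroup of a connected Lie group, so they are central. The vector $b$ of such a translation is then holonomy invariant, and extends to a parallel vector field, which is a gradient. Transporting $(b,0)$ around a loop $c$ changes $p$ by $-\oint\la b,\dot c\ra=0$. Hence $|b|^2=0$.

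So the holonomy group of \eqref{conn} is isomorphic to that of $g$, which is compact \cite[Chapter IV, \S5]{KN}. Averaging the function $p$ over this group, we obtain a parallel function $p+\la Z,\xi\ra$. Thus \eqref{conc} has a solution.
\end{proof}

\begin{Lemma}\label{l:hol}
Let $\rho$ be admissible on an open set $O\ne\varnothing$, with $q(x,\cdot)\not\equiv0$ for all $x\in O$. Suppose that $(P_K)$ holds on $O$ with a constant $K$. Then $O$ contains a geodesic ball $B$ on which \eqref{sin} has a solution with $\lambda\not\equiv0$. If $K=0$, then \eqref{conc} has a solution on $B$.
\end{Lemma}

\begin{proof}
\emph{Step 1.} We construct functions $\rho_0=\rho$, $\rho_1=q$, $\rho_2,\dots$ such that, with $\rho_{-1}=0$,
\begin{equation}\label{rec}
D\rho_j=(j+1)\rho_{j+1}\,\xi-K\p\rho_{j-1}.
\end{equation}
For $j=0$ this is \eqref{adm}. Let $j\ge1$, and suppose that \eqref{rec} holds for all smaller indices. By \eqref{ricci}, $D\wedge\p\rho_{j-2}=(j-1)\,\xi\wedge\p\rho_{j-1}$. Applying $D\wedge$ to the equation with index $j-1$, we therefore get
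\[
(\cR-K)(\xi\wedge\p\rho_{j-1})=-j\,\xi\wedge(D\rho_j+K\p\rho_{j-1}).
\]
By $(P_K)$ both sides vanish. So $D\rho_j+K\p\rho_{j-1}$ is a multiple of $\xi$, and this defines $\rho_{j+1}$.

\emph{Step 2.} The horizontal lift of $X$ for the connection \eqref{conn} is the vector field
\[
D_X+Kp\,\p_X-\la\xi,X\ra\frac{\p}{\p p}
\]
on $E$. Its coefficients are polynomial in $p$, so it acts on formal power series in $p$. Equations \eqref{rec} say that all these fields annihilate the series $\sum_j\rho_jp^j$. Their iterated commutators then annihilate it too. These commutators yield the linear vector fields on the fibres given by the curvature of $\hat\nabla$ and its covariant derivatives. By definition, the latter span the infinitesimal holonomy algebra.

Choose a geodesic ball $B\subset O$ on which this algebra has constant dimension. Then at each point of $B$ it equals the Lie algebra $\mathfrak h$ of the holonomy group $H$ of $E|_B$, see \cite[Chapter II, \S10]{KN}. Setting $p=0$, we obtain at each point of $B$:
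\begin{equation}\label{key}
\la w,\xi'\ra+q\,p'=0\qquad\text{whenever }(\xi',p')\in\mathfrak h\cdot(\xi,0).
\end{equation}

\emph{Step 3: $K=0$.} If $\mathfrak h$ contains the infinitesimal translation by $b$, then \eqref{key} gives $q\la b,\xi\ra=0$ for all $\xi$, so $b=0$. By Lemma \ref{l:aff}, equation \eqref{conc} has a solution $Z$ on $B$. Then $\la a\xi,\xi\ra=\la Z,\xi\ra^2$ solves \eqref{sin} with $\lambda=Z\not\equiv0$.

\emph{Step 4: $K\ne0$.} Take a unit vector $\xi$ with $q\ne0$. The nonzero functional $(\xi',p')\mapsto\la w,\xi'\ra+qp'$ vanishes on $(\xi,0)$ and on $\mathfrak h\cdot(\xi,0)$. So the $H$-orbit of $(\xi,0)$ is not open in the quadric $\{|\xi|^2+Kp^2=1\}$.

It follows that $H$ is reducible. For $K<0$ this holds because the only connected irreducible subgroup of $SO(n,1)$ is $SO_0(n,1)$, see \cite{DO}. For $K>0$ we use the Berger--Simons theorem \cite{Be,Sim}: a Riemannian manifold whose restricted holonomy group is irreducible and not transitive on the unit sphere is locally symmetric. The norm of the curvature of a cone scales as $r^{-2}$. So a locally symmetric cone is flat, and its holonomy is reducible.

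Next we find a parallel quadratic form $Q$ on $E|_B$ that is not a multiple of $|\xi|^2+Kp^2$. If $H$ has a proper nonzero nondegenerate invariant subspace, take the squared length of the projection onto it. Otherwise $K<0$ and $H$ preserves a null line. The corresponding parallel line bundle meets $\{p=0\}$ only in zero, so its curvature vanishes. It therefore has a nonzero parallel section, and we take the square of the scalar product with this section.

Write $Q=\la a\xi,\xi\ra+2p\la\lambda,\xi\ra+\mu p^2$. The condition that $Q$ be parallel consists of \eqref{sin} and the equations
\[
\nabla\lambda=\mu\,\mathrm{id}-Ka,\qquad d\mu=-2K\lambda .
\]
If $\lambda\equiv0$, they give $Q=\frac{\mu}{K}(|\xi|^2+Kp^2)$ with $\mu$ constant. So $\lambda\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\rho$ be given by Lemma \ref{l:four}. Replace $O$ by its nonempty open subset on which $q(x,\cdot)\not\equiv0$. If $\rho(x,\cdot)$ is of quadratic type for all $x\in O$, apply Lemma \ref{l:quad}.

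The set of points where $\rho(x,\cdot)$ is of quadratic type is closed, since in \eqref{quad} we may take $a$ trace-free and of norm 1. So in the remaining case $O$ contains a connected open set to which Lemmas \ref{l:const} and \ref{l:hol} apply. In both cases we get a local solution of \eqref{sin} with $\lambda\not\equiv0$.
\end{proof}

\subsection{Proof of Theorems \ref{t2}, \ref{t3} and Corollaries \ref{c1}, \ref{c2}}

Let $F$ be essentially Berwald. Then \emph{$(P_0)$ holds everywhere.} Indeed, the function $f=F(x,\xi)/|\xi|$ is parallel, and it is not constant on any fibre because $F$ is not Riemannian. By \eqref{ricci}, $\cR(\xi\wedge\p f)=0$. For $n=2$ this forces $\cR=0$. For $n\ge3$ we apply the last statement of Lemma \ref{l:alg} to the graph of $\cR$.

\begin{proof}[Proof of Theorem \ref{t2}]
Lemmas \ref{l:four} and \ref{l:hol} give the ball $B$ and the field $Z$. It remains to describe $\rho$. On the unit sphere bundle of $B$ put
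\[
\eta=\tau_y^{-1}\xi,\qquad s=\la\xi,Z(y)\ra .
\]
Let $\mathfrak g$ be the holonomy algebra of $g$ on $B$. Every $A\in\mathfrak g$ lifts to an element of $\mathfrak h$. This element annihilates $p+\la Z,\xi\ra$, so it sends $(\xi,0)$ to $(A\xi,-\la Z,A\xi\ra)$. By \eqref{key}, $\la w,A\xi\ra=q\la Z,A\xi\ra$. Together with \eqref{adm} and \eqref{conc}, this shows that $d\rho=q\,ds$ on all sums of a horizontal vector and a vertical vector $A\xi$ with $A\in\mathfrak g$. In the trivialization $\tau$ the connection form takes values in $\mathfrak g$. So these sums are exactly the tangent vectors on which $d\eta\in\mathfrak g\,\eta$.

For $y=\exp_xz$, equation \eqref{conc} gives $s=\la\eta,Z(x)+z\ra$. Thus $(\eta,s)$ is a submersion whose fibres are hyperplane sections of a ball, and so are connected. Hence $\rho=\Phi(\eta,s)$ for a smooth function $\Phi$ on the image of this submersion, and $\Phi$ is annihilated by $\mathfrak g$. Conversely, for any such $\Phi$ the function $\rho=\Phi(\eta,s)$ satisfies $D\rho=\Phi_s\,\xi$. Formula \eqref{crofton} and its converse now follow from Remark \ref{r:cos}.
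\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemma \ref{l:four} it suffices to show that $q\equiv0$ for every admissible $\rho$.

Suppose $M$ is closed. By \eqref{first} and $(P_0)$ we have $\xi\wedge Dq=0$. Transport a unit vector $\xi$ parallelly along a unit speed geodesic $\gamma$ orthogonal to it. Then $q$ is constant along $\gamma$, and $\frac{d}{dt}\la w,\dot\gamma\ra=q$ by \eqref{first}. Since $w$ is bounded on the unit sphere bundle, $q=0$.

Now let $g$ be complete and not flat. Passing to the universal cover, we assume that $M$ is simply connected. The holonomy group preserves $F$, so it is not transitive on the unit sphere. By the theorems of Berger--Simons and de Rham, either $g$ is symmetric, or $M=M_1\times M_2$ is a product of complete manifolds of positive dimension with $M_2$ not flat.

If $Z$ satisfies \eqref{conc}, the flow $\varphi_t$ of $-Z$ multiplies the metric by $e^{-2t}$, so
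\begin{equation}\label{scale}
|\cR|(\varphi_tx)=e^{2t}\,|\cR|(x).
\end{equation}
In the symmetric case $|\cR|$ is a nonzero constant. Thus \eqref{conc} has no local solutions, and $q\equiv0$ by Lemma \ref{l:hol}.

In the product case, \eqref{conc} has no global solution on $M_2$. Indeed, $|Z|$ would decay like $e^{-t}$ along $\varphi_t$. The forward trajectories would have finite length and stay in compact sets, and \eqref{scale} would force $M_2$ to be flat. So by Lemma \ref{l:aff} the holonomy group of \eqref{conn} on $M_2$, with $K=0$, contains at each point the translations by $tb$, $t\in\R$, for some $b\neq0$.

Let $\gamma:\R\to M_1$ be any unit speed geodesic. On $TM_2\oplus\R$ consider the function
\[
\Psi(y,\eta,p)=\rho\bigl((\gamma(p),y),\ (\dot\gamma(p),\eta)\bigr).
\]
Suppose $(\eta(t),p(t))$ is $\hat\nabla$-parallel along a curve $y(t)$, so that $\eta$ is parallel and $\dot p+\la\eta,\dot y\ra=0$. Then the vector $(\dot\gamma(p),\eta)$ is parallel along the curve $(\gamma(p(t)),y(t))$ and orthogonal to it. So $\Psi$ stays constant. Thus $\Psi$ is holonomy invariant, and $q=\p\Psi/\p p$ vanishes whenever $\la b,\eta\ra\ne0$. By homogeneity and continuity, $q\equiv0$.
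\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Here $n\ge3$. By a local theorem of Sinjukov \cite{Si1}, a metric geodesically equivalent to a locally symmetric metric of nonconstant curvature is affine equivalent to it. So the first claim follows from Theorem \ref{t1}. The spaces listed in the second claim are simply connected, and their holonomy groups are transitive on the unit spheres. Hence $\beta=df$ and $F_0=c\sqrt{g(v,v)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Theorem \ref{t1} gives a local solution of \eqref{sin} with $\lambda\not\equiv0$. Solutions of \eqref{sin} correspond to parallel sections of a linear connection built from $g$, see \cite{EM}, and in our case this connection is analytic. For an analytic connection on a simply connected manifold, the local holonomy groups equal the full one \cite[Chapter II, \S10]{KN}. So the solution extends to $M$. Since $M$ is closed, adding a multiple of the identity makes it positive definite.
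\end{proof}

\subsection{The assumptions cannot be dropped}\label{s:sharp}

In each example below, Remark \ref{r:cos} turns a positive even admissible function into a Finsler metric.

\begin{example}
For $n=2$, rotation of $\xi$ through a right angle identifies admissible functions with first integrals of the geodesic flow that are homogeneous of degree 0. So every surface locally has nontrivial geodesically equivalent Finsler metrics, compare \cite{ABe}. A nontrivial Riemannian one would give a nontrivial quadratic integral, and a generic metric has none, even locally \cite{KrM}. Thus Theorem \ref{t1} fails for $n=2$.
\end{example}

\begin{example}
Let $N$ be $\R^m$, $m\ge2$, with the metric changed inside the unit ball so that it contains a piece of a round sphere. The product $M=N\times(-1,1)$ carries the essentially Berwald metric $\bigl(|v|^2+\varepsilon(|v_N|^4+v_{m+1}^4)^{1/2}\bigr)^{1/2}$, for small $\varepsilon>0$. Hyperplanes of $\R^{m+1}$ close to $\{x_1=3\}$ miss the modified part of $M$. Let $\Phi\ge0$ be a bump function on the space of hyperplanes, supported on such hyperplanes. Let $\rho(x,\xi)-1$ be the value of $\Phi$ on the hyperplane through $x$ orthogonal to $\xi$.

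Then $\rho$ is admissible and gives a nontrivial $\bar F$ on all of $M$. But over the spherical piece $g$ is locally symmetric of nonconstant curvature, so there is no field $Z$ and no nontrivial Riemannian metric there. Thus the conclusions of Theorems \ref{t1} and \ref{t2} need not hold near every point, and Theorem \ref{t3} fails without completeness.
\end{example}

\begin{example}
Change the round metric of $S^4$ inside a small cap so that it contains a piece of $\mathbb{C}P^2$. A bump function supported on great spheres that miss the cap gives, in the same way, a nontrivial Finsler metric on $S^4$. On the inserted piece every solution of \eqref{sin} is parallel by \cite{Si1}, hence a constant multiple of the identity. Since solutions correspond to parallel sections of a connection, a global solution is such a multiple everywhere. Thus Corollary \ref{c2} fails for smooth metrics.
\end{example}

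\end{document}
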